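\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\uto}{\uparrow}
\newcommand{\dto}{\downarrow}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Spectral characterisation of ageing]
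{Spectral characterisation of ageing: Glauber dynamics of the Ising
$p$-spin models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the heat-bath dynamics of the Ising mixed $p$-spin models
after a quench from a random configuration. We take first the
thermodynamic limit and then large waiting times. We show that ageing
of the response, in the sense of long-term memory, can be read off from
the spectral measure $\mu$ of the relaxation of the spins. Off one
critical temperature, there is no memory if and only if
$\int x^{-1}\mu(dx)<\infty$. When there is memory, the state is exactly
marginally stable and the Stieltjes transform of $\mu$ diverges at least
like $\la^{-1/2}$. For every mixture, this second case occurs at all
temperatures below the predicted dynamical transition. In particular,
the thermoremanent magnetisation then stays bounded away from zero.
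\end{abstract}

\maketitle

\section{Introduction}

A spin glass that is cooled suddenly does not forget its history. If a
weak field is applied during a waiting time and is then removed, part of
the magnetisation survives for a time that grows with the age of the
sample \cite{V}. This is the basic experiment on \emph{ageing}. In the
mean field theory of Cugliandolo and Kurchan \cite{CK1,CK2} it reflects
\emph{long-term memory}: the remote past keeps contributing to the field
felt by a spin, although on every bounded time window the system looks
as if it were in equilibrium.

Bovier and Faggionato \cite{BF} asked whether ageing of a Markov process
can be recognised from spectral data. For the REM-like trap model they
traced it to a singularity of the spectral density at the origin, and
they proposed this as a guide for more realistic models. Ageing on
exponentially long time scales has since been proved for random hopping
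dynamics of $p$-spin models \cite{BBC} and for the Metropolis dynamics
of the REM \cite{CW,Ga}. Here we take up the question for the Glauber
dynamics of the Ising $p$-spin models, on time scales that do not grow
with the volume.

For these models physics makes definite predictions. There should be a
dynamical temperature \cite{KT}, which for $p\geq3$ lies above the
static one. Below it, a quench should lead to states that are
\emph{marginally stable}, relax slowly \cite{SZ}, and carry long-term
memory \cite{CK1,CK2}. Rigorous work has mainly concerned other
questions or other models. Limit equations on bounded time intervals
were obtained in \cite{BG,Gr,BDG2,DGPZ}. Mixing from the worst initial
state is studied in \cite{KW,OA}, and the shattering of the Gibbs
measure for large $p$ in \cite{EA}. For spherical models, ageing is
known when $p=2$ \cite{BDG1}, and Sellke \cite{Se} identified the energy
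reached at low temperature in the pure case. The closest result to ours
is that of Huang and Sellke \cite{HS}, who showed that spherical
Langevin dynamics does not find strictly stable wells.

We prove these predictions for all Ising mixtures, at all temperatures
below the dynamical one, and we show that the three properties just
named are equivalent. This gives a spectral characterisation of ageing
for a genuine spin glass dynamics. It is ageing of the response that we
obtain. We do not prove that the correlation function eventually drops
to zero. That property is disputed even in the physics literature
\cite{Be,FFR}.

Several ideas come from earlier work. The control of the
fluctuation-dissipation relation by entropy production is due to
Cugliandolo, Dean and Kurchan \cite{CDK}; see also \cite{LM}. The
stability inequality goes back, heuristically, to \cite{SZ}. A
heuristic treatment of the equilibrium Glauber dynamics for $p=2$ is in
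\cite{Sz}. The representation of a memory kernel by auxiliary modes is
classical \cite{Zw}. The device of deforming the noise continuously, so
as to produce two nearby states, is that of \cite{HS}.

After stating the results, we proceed in two parts. In the first
(Sections \ref{local} and \ref{spectral}) we identify the dynamics at
large waiting times and study its spectrum by a variational principle.
In the second (Section \ref{marginal}) we compare two copies of the
dynamics and deduce marginal stability and memory. The thermodynamic
limit and a gradient estimate are proved in the appendices.

\section{The Glauber dynamics of the $p$-spin models}\label{model}

Fix a nonzero polynomial $\xi(r)=\sum_{p\geq2}\gamma_p^2r^p$ and an
inverse temperature $\beta>0$, and put
$$\nu:=\beta^2\xi'.$$
For $\s\in\{-1,1\}^N$ let
$$
\cH_N(\s):=\sum_p\gamma_p\Bigl(\frac{p!}{N^{p-1}}\Bigr)^{1/2}
\sum_{i_1<\dots<i_p}J_{i_1\dots i_p}\s_{i_1}\cdots\s_{i_p},
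$$
with independent standard Gaussian couplings. We write
$\partial_if:=\frac12(f|_{\s_i=1}-f|_{\s_i=-1})$, and we call
$h_i:=\beta\partial_i\cH_N$ the local field. Each site carries a Poisson
clock of rate one. When it rings, the spin takes the value $s$ with
probability $p(s|h_i)$, where $p(s|h):=e^{sh}/(2\cosh h)$. The generator
$$\LL f=\sum_i(\tanh h_i-\s_i)\,\partial_if$$
is reversible for the Gibbs measure $\pi\propto e^{\beta\cH_N}$, and we
set $P_t:=e^{t\LL}$. The initial configuration is uniform and
independent of the couplings. The symbol $\EE$ averages over all
randomness, $\|\cdot\|$ applied to a random variable is its $L^2$ norm,
$Z$ is a standard Gaussian variable, and $K$ denotes constants.

We are interested in two quantities. The first is the correlation
function
$$C_N(t,s):=\frac1N\sum_i\s_i(t)\s_i(s).$$
The second is the \emph{thermoremanent magnetisation} $\cM_N(t,w)$. Add
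$\ep$ to all local fields during the waiting period $[0,w]$; then
$\cM_N(t,w)$ is the derivative at $\ep=0$ of $\EE N^{-1}\sum_i\s_i(t)$,
for $t\geq w$. Introduce the martingales
$$
M_i(t):=\sum_{\text{rings }u\leq t\text{ of }i}
\bigl(\s_i(u)-\tanh h_i(u)\bigr).
$$
Differentiating the likelihood gives
$\cM_N(t,w)=N^{-1}\sum_{i,j}\EE\,\s_i(t)M_j(w)$. The terms with $i\neq j$
vanish, as one sees by changing the sign of $\s_i$ and of all couplings
containing $i$. Hence $\cM_N(t,w)=\EE\,\s_1(t)M_1(w)$.

The thermodynamic limit is described by one \emph{effective spin}
$\s(t)$. It starts from a uniform value and is updated as above, in the
field
\begin{equation}\label{field}
h(t)=G(t)+\int_0^t\nu'(C(t,u))R(t,u)\,\s(u)\,du .
\end{equation}
Here $G$ is an independent centred Gaussian process with covariance
$\nu(C(t,s))$. With $M$ defined like $M_i$, the functions $C$ and $R$
have to satisfy
\begin{equation}\label{self}
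C(t,s)=\EE\,\s(t)\s(s),\qquad
\cM(t,s):=\int_0^sR(t,u)\,du=\EE\,\s(t)M(s)\qquad(s\leq t).
\end{equation}

\begin{prop}\label{dmft}
Equations \eqref{field} and \eqref{self} have a solution with
$0\leq C,R\leq1$ and $\EE\s(t)=0$, such that, as $N\uto\infty$,
$C_N(t,s)\to C(t,s)$ in probability and $\cM_N(t,s)\to\cM(t,s)$.
Moreover, the joint law of the rings of site $1$ in a bounded interval,
of its spin, and of its field at the rings and at finitely many fixed
times, converges to that of the effective spin.
\end{prop}

The proof is in Appendix \ref{limit}. Note that $C$ is Lipschitz. We
now let the waiting time $w$ grow. Consider the time-averaged
magnetisation and the part of the field \eqref{field} due to the remote
past,
\begin{equation}\label{mY}
m_{w,L}:=\frac1L\sum_{j=1}^L\s(w-j),\qquad
Y_{w,L}:=\int_0^{w-L}\nu'(C(w,u))R(w,u)\,\s(u)\,du .
\end{equation}

\begin{prop}\label{states}
Every sequence of waiting times tending to infinity has a subsequence
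$w_n$ with the following properties. There are $q\in[0,1)$ and a measure
$\mu$ on $(0,\infty)$ such that
$$
\lim_{n\uto\infty}C(w_n+t,w_n+s)=q+c(|t-s|),\qquad
c(\tau):=\int e^{-x\tau}\mu(dx).
$$
The response $R(w_n+t,w_n+s)$ converges weakly in $s<t$ to $-c'(t-s)$.
As $n\uto\infty$ and then $L\uto\infty$, the pair
$(m_{w_n,L},Y_{w_n,L})$ converges in law to a pair $(m,Y)$ with
$\EE m^2=q$.
\end{prop}

We call $(q,\mu,m,Y)$ a \emph{limit state}. The measure $q\delta_0+\mu$
is the limiting spectral measure of $-\LL$ seen by the spins at large
waiting times, and $q$ is the Edwards--Anderson parameter. We set
$$
A:=\EE(1-m^2)^2,\qquad \hat c(\la):=\int\frac{\mu(dx)}{\la+x}.
$$
A limit state has \emph{long-term memory} if $Y$ is not a.s.\ zero. It
is \emph{marginally stable} if $\nu'(q)A=1$, that is, if its replicon
eigenvalue $1-\nu'(q)A$ vanishes. Our first result is the spectral
characterisation.

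\begin{theorem}\label{main1}
Every limit state satisfies $\nu'(q)A\leq1$. If $\nu'(0)\neq1$, which
is automatic when $\gamma_2=0$, the following properties of a limit
state are equivalent:
\begin{enumerate}[(i)]
\item it has long-term memory;
\item $q>0$;
\item it is marginally stable;
\item $\liminf_{\la\dto0}\sqrt\la\,\hat c(\la)>0$;
\item $\int x^{-1}\mu(dx)=\infty$.
\end{enumerate}
\end{theorem}

The second result tells when these properties hold. Let
$$
F(v):=\EE\tanh(v+\sqrt vZ),\qquad
\beta_d:=\sup\bigl\{\beta:\ F(\beta^2\xi'(r))\leq r\ \ \forall r\in(0,1)\bigr\}.
$$
This is the predicted dynamical transition point \cite{KT,FLPR}. It
equals $1$ for $\xi(r)=r^2/2$, and it behaves like $\sqrt{2\log p/p}$
for $\xi(r)=r^p$ with $p$ large.

\begin{theorem}\label{main2}
Let $\beta>\beta_d$. There is $\kappa>0$ such that, for every
$\tau\geq0$,
$$
\liminf_{w\uto\infty}C(w+\tau,w)\geq\kappa,\qquad
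\liminf_{w\uto\infty}\cM(w+\tau,w)\geq\kappa .
$$
Every limit state has long-term memory, is marginally stable, and
satisfies
\begin{equation}\label{sing}
\int\frac{\mu(dx)}{\la+x}\geq
\frac1{\nu'(q)}\Bigl(\frac1{\sqrt\la}-\frac12\Bigr)\qquad\forall\la>0 .
\end{equation}
\end{theorem}

\noindent{\bf Remark.} The bound \eqref{sing} is the counterpart of the
singular spectral density of \cite{BF}. It holds at every
$\beta>\beta_d$, without tuning any parameter, and it shows that
infinitely many time scales are present above the plateau.

\smallskip
\noindent{\bf Remark.} If $q>0$ then $A<1-q$, and the state is marginally
stable (Proposition \ref{marg}). So there is no memory when
$\nu'(r)(1-r)\leq1$ on $[0,1]$. For $\xi(r)=r^2/2$ this covers all
$\beta\leq\beta_d$. For $p\geq3$ we do not prove that memory is absent
all the way up to $\beta_d$.

\section{The dynamics at large waiting times}\label{local}

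Let $\nabla h$ be the matrix $(\partial_jh_i)$. With probability at
least $1-e^{-N}$ we have, for all $\s$,
\begin{equation}\label{good}
|\cH_N|\leq KN,\qquad |h|\leq K\sqrt N,\qquad\|\nabla h\|_{\rm op}\leq K .
\end{equation}
Indeed, after passing to a net of unit vectors, the three quantities are
controlled by maxima of exponentially many centred Gaussian variables,
of variance $O(N)$, $O(1)$ and $O(1/N)$ respectively. In this section we
condition the couplings on \eqref{good}, which does not affect
Proposition \ref{dmft}. By multilinearity, $h$ is then $K$-Lipschitz in
$\s$. Fatou's lemma gives, for the effective spin, $\|h(t)\|\leq K$ and
$\|h(t)-h(s)\|^2\leq K|t-s|$.

\subsection{Entropy production}

Let $\rho_t$ be the law of the configuration at time $t$ given the
couplings, and put
$$
d_i:=\tanh h_i-\rho_t(\s_i\,|\,\s_j,j\neq i),\qquad
\iota_N(t):=\frac1N\sum_i\EE\,d_i^2 .
$$
Let $D_N(t)$ be the relative entropy of $\rho_t$ with respect to $\pi$.
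Then $-D_N'$ is the sum over $i$ of the mean symmetrised relative
entropies between the conditional laws of $\s_i$ under $\rho_t$ and
under $\pi$. Pinsker's inequality gives $N\iota_N\leq-\EE D_N'$. Also
$0\leq D_N\leq KN$. By Helly's theorem we may restrict $N$ to a
subsequence along which $\EE D_N/N$ converges to a bounded decreasing
function. Then
\begin{equation}\label{iota}
\lim_{w\uto\infty}\limsup_{N\uto\infty}\int_{w-L}^{w+L}\iota_N(t)\,dt=0
\qquad\forall L .
\end{equation}

\begin{lemma}\label{fdt}
Fix $u<u'$ and a bounded continuous function $\varphi$. Uniformly over
functionals $|\Phi|\leq1$ of the effective spin and its field after time
$w+u'$,
$$
\lim_{w\uto\infty}\EE\Bigl[\Phi\sum_{\text{\rm rings }v\in(w+u,w+u']}
\varphi(h(v))\bigl(\s(v-)-\tanh h(v)\bigr)\Bigr]=0 .
$$
\end{lemma}

\begin{proof}
Consider the same expression for site $i$ at finite $N$. Given a ring of
$i$ at time $v$ and the configuration just before it, the conditional
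mean of $\Phi\,\varphi(h_i(v))$ does not depend on $\s_i(v-)$. We may
therefore replace $\s_i(v-)-\tanh h_i(v)$ by $-d_i$. Averaging over $i$
gives the bound $\sup|\varphi|\int_{w+u}^{w+u'}\sqrt{\iota_N}$. Now use
Proposition \ref{dmft}, first for smooth cylinder functionals, and
\eqref{iota}.
\end{proof}

For $\varphi=1$ the sum is the increment of $M-\s$. Lemma \ref{fdt} is
thus a form of the fluctuation-dissipation theorem.

Let $\cF_s$ be generated by the rings, the effective spin and its field
up to time $s$. It contains the past of $G$, and $\EE[G(t)|\cF_s]$ is
the orthogonal projection of $G(t)$ on the span of that past. Write
$\nu(r)=\sum_{k\geq1}b_kr^k$. For a square integrable random variable
$f$, put
$$
\Psi(f):=\bigoplus_k\sqrt{b_k}\,f^{\otimes k},\qquad\text{so that}\qquad
\langle\Psi(f),\Psi(g)\rangle=\nu(\EE fg).
$$
By \eqref{self}, the map $G(t)\mapsto\Psi(\s(t))$ extends to an
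isometry. Under it,
\begin{equation}\label{proj}
\EE[G(t)|\cF_s]\ \mapsto\ P\,\Psi\bigl(\EE[\s(t)|\cF_s]\bigr),
\end{equation}
where $P$ projects on the closed span of $\{\Psi(\s(u)):u\leq s\}$. This
holds because $\s(t)$ and $\EE[\s(t)|\cF_s]$ have the same inner products
with these $\s(u)$.

\begin{lemma}\label{rev}
Every sequence of waiting times tending to infinity has a subsequence
$w_n$ for which the following holds. There are Laplace transforms
$k_\s$, $k_h$ and $k_G=\nu(k_\s)$ of finite measures on $[0,\infty)$,
such that $C(w_n+t,w_n+s)\to k_\s(|t-s|)$. For $X\in\{\s,h,G\}$,
$s\in\RR$ and a finitely supported signed measure $\fm$ on $[0,\infty)$,
the variable $X_\fm:=\int X(w_n+s+a)\,\fm(da)$ satisfies
\begin{align}
\limsup_n\|X_\fm\|^2&\leq\iint k_X(|a-b|)\,\fm(da)\fm(db),\label{P1}\\
\limsup_n\bigl\|\EE[X_\fm|\cF_{w_n+s}]\bigr\|^2
&\leq\iint k_X(a+b)\,\fm(da)\fm(db).\label{P2}
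\end{align}
\end{lemma}

\begin{proof}
Call $f:\{-1,1\}^N\to\RR^N$ regular if $|f|\leq K\sqrt N$ and
$\|\nabla f\|_{\rm op}\leq K$. The maps $\s$ and $h$ are regular. By
Lemma \ref{grad}, so are their images under $P_a$, for bounded $a$. Set
$(f,g)_t:=N^{-1}\EE\,f(\s(t))\cdot g(\s(t))$. For regular $f,g$,
$$
f\cdot\LL g-g\cdot\LL f=\sum_j(\tanh h_j-\s_j)\,U_j,\qquad
U_j:=f\cdot\partial_jg-g\cdot\partial_jf .
$$
Here $U_j$ does not depend on $\s_j$, and $|U|\leq K\sqrt N$. Under the
expectation we may replace $\tanh h_j-\s_j$ by $d_j$. The same applies
to $\LL(f\cdot g)$, since the gradient of $f\cdot g$ has norm at most
$K\sqrt N$. Hence
$$
\bigl|(f,\LL g)_t-(\LL f,g)_t\bigr|+\Bigl|\frac d{dt}(f,g)_t\Bigr|
\leq K\sqrt{\iota_N(t)} .
$$
Apply the first bound to the derivative in $u$ of
$(P_uf,P_{a+b-u}f)_t$, and use the second to change $t$. For
$f\in\{\s,h\}$, bounded $a,b$, and $t,t'\in[w-L,w+L]$, we get
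\begin{equation}\label{sym}
\bigl|(P_af,P_bf)_t-(f,P_{a+b}f)_{t'}\bigr|
\leq K\Bigl(\int_{w-L}^{w+L}\iota_N\Bigr)^{1/2},
\end{equation}
with $K$ independent of $w$ and $N$.

The functions $(t,\tau)\mapsto(f,P_\tau f)_t$ are bounded and
equicontinuous. Pass to a subsequence in $N$, and then in $w$, so that
$(f,P_\tau f)_{w_n}\to k_f(\tau)$. By \eqref{sym} and \eqref{iota}, the
kernel $k_f(a+b)$ is positive semidefinite. A bounded continuous
function with this property is the Laplace transform of a finite measure
on $[0,\infty)$ \cite[Ch.~VI, \S21]{W}.

For $X\in\{\s,h\}$, \eqref{P1} follows from \eqref{sym} and Fatou's
lemma. To get \eqref{P2}, test $X_\fm$ against a smooth cylinder
functional of the past. At finite $N$, use the Markov property, the
Cauchy--Schwarz inequality and \eqref{sym}.

For $X=G$, \eqref{P1} is immediate. By \eqref{P2} for $\s$, the Gram
matrix of the variables $\EE[\s(w_n+s+a)|\cF_{w_n+s}]$ is asymptotically
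dominated by $(k_\s(a+b))$. By Schur's product theorem, this domination
is preserved when $\nu$ is applied entrywise. Now \eqref{P2} for $G$
follows from \eqref{proj}.
\end{proof}

Put $c_X:=k_X-k_X(\infty)$, $q:=k_\s(\infty)$ and $c:=c_\s$. Write
$c_G(\tau)=\int e^{-x\tau}\mu_G(dx)$, and set
$$
\Sigma:=-c_G',\qquad \chi:=c(0)=1-q,\qquad \chi_G:=c_G(0)=\nu(1)-\nu(q).
$$
Lemma \ref{fdt} with $\Phi=\s(w_n+t)$ shows that $R(w_n+t,w_n+u)$
converges weakly to $-c'(t-u)$. Therefore the kernel in \eqref{field}
converges weakly to $\Sigma(t-u)$.

\subsection{Separating slow and fast variables}

We move the origin of time to $w_n$. For $L\in\NN$, $t\geq-L$ and
$X\in\{\s,h,G\}$, let
$$X^L(t):=\EE[X(t)|\cF_{-L}].$$
The processes $X$, $X^L$ and $M-M(0)$ are locally bounded and
equicontinuous in $L^2$, uniformly in $n$. Along a further subsequence
their finite dimensional distributions converge jointly. We use the same
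letters for the limits. Integrals in time, and integrals of continuous
functions against $dM$ and $d\s$, are uniform $L^2$ limits of Riemann
sums. They therefore pass to the limit too.

By \eqref{P1}, the averages $\ell^{-1}\sum_{j=1}^\ell X(s+j)$ converge in
$L^2$ as $\ell\uto\infty$, uniformly in $s$, to a variable $\bar X$ that
does not depend on $s$. We set
$$m:=\bar\s,\qquad H:=\bar h-\chi_Gm,\qquad Y:=H-\bar G .$$
Then $\EE m^2=q$, and $\bar G$ is a centred Gaussian of variance
$\nu(q)$. The variables $\bar X$ are limits both of averages over the
remote past and of averages over the remote future. Apply \eqref{P2} to
the difference between $X(t)$ and a future average, and compare the
latter with an average over times before $-L$. This gives
\begin{equation}\label{slow}
\|X^L(t)-\bar X\|^2\leq c_X\bigl(2(t+L)\bigr).
\end{equation}

Subtract from \eqref{field} its conditional expectation. In the limit,
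$$
h(t)-h^L(t)=G(t)-G^L(t)+\int_{-L}^t\Sigma(t-u)\bigl(\s(u)-\s^L(u)\bigr)du .
$$
Letting $L\uto\infty$, we obtain
\begin{equation}\label{hlim}
h(t)=H+G(t)-\bar G+\int_{-\infty}^t\Sigma(t-u)\s(u)\,du .
\end{equation}
Similarly, conditioning \eqref{field} on $\cF_{-L}$ shows that
$Y_{w_n,L}$ is bounded in $L^2$ and converges in law to
\begin{equation}\label{Ylim}
h^L(0)-G^L(0)-\int_{-L}^0\Sigma(-u)\s^L(u)\,du .
\end{equation}
This tends to $Y$ in $L^2$ as $L\uto\infty$. So Proposition \ref{states}
is proved, apart from $q<1$, which follows from the next result.

\begin{prop}\label{equil}
We have $m=\tanh H$. Given $H$, the limit process $(\s(t))_{t\geq0}$ has
the following description. The initial spin has law $p(\cdot|H)$. Given
$\s(0)$, let $\Gamma$ be Gaussian with mean $H+c_G(t)\s(0)$ and
covariance $c_G(|t-s|)$. The spin is updated at rate one in the field
$\Gamma(t)+\int_0^t\Sigma(t-u)\s(u)\,du$.
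\end{prop}

\begin{proof}
Define $\Gamma(t):=h(t)-\int_0^t\Sigma(t-u)\s(u)du$ for $t\geq0$. The
corresponding variable before the limit is the sum of $G(t)$ and a
functional of the spins before time $0$. Given $G$ and $\cF_0$, the spin
then evolves in the way stated, with the kernel of \eqref{field} in
place of $\Sigma$. By the explicit formula \eqref{expl}, this property
passes to the limit. It remains to find the law of $(\s(0),\Gamma)$
given $(m,H)$.

\emph{Step 1: the law of $\Gamma$.} Let
$\Phi=\varphi(\s(0),\Gamma(t_1),\dots,\Gamma(t_k))\,W$, where $\varphi$
is smooth and bounded with bounded derivatives. At first, let $W$ be a
smooth bounded cylinder functional of the path before $-L$. The function
$k_L(u):=\Cov(G(t)-G^L(t),G(u))$ vanishes for $u\leq-L$. Apply the
integration by parts formula \eqref{ibp} before the limit, and let
$n\uto\infty$:
\begin{equation}\label{st1}
\EE\bigl[(G(t)-G^L(t))\Phi\bigr]=\sum_jk_L(t_j)\,\EE\,\partial_j\Phi
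+\EE\Bigl[\Phi\int_{-L}^0k_L\,dM\Bigr].
\end{equation}
Here $\partial_j$ is the derivative in $\Gamma(t_j)$. By approximation,
\eqref{st1} holds when $W$ is a bounded continuous function of $(m,H)$.
But then $\Phi$ is also a functional of the path after time $0$. By
Lemma \ref{fdt} we may replace $dM$ by $d\s$.

For $u\geq-L$ we have $k_L(u)=c_G(|t-u|)-e_L(u)$, where
$$e_L(u):=\Cov\bigl(G^L(t)-\bar G,\,G^L(u)\bigr).$$
By \eqref{slow}, $\sup|e_L|\to0$. The total variation of $e_L$ on
$[-L,0]$ also tends to zero. To see this, take
$\fm=\sum_i\pm(\delta_{a_{i+1}}-\delta_{a_i})$ with $a_i$ increasing.
Then $|\int e^{-xa}\fm(da)|\leq1$ for all $x\geq 0$, so the right side of
\eqref{P2} is at most $\nu(1)$. Hence the variation is at most
$\sqrt{\nu(1)}\,\|G^L(t)-\bar G\|$. It follows that
$$
\int_{-L}^0k_L\,d\s\ \longrightarrow\
c_G(t)\s(0)-\int_{-\infty}^0\Sigma(t-u)\s(u)\,du .
$$
Together with \eqref{hlim}, this turns \eqref{st1} into
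$$
\EE\bigl[(\Gamma(t)-H-c_G(t)\s(0))\Phi\bigr]
=\sum_jc_G(|t-t_j|)\,\EE\,\partial_j\Phi .
$$
This is Stein's characterisation of the asserted Gaussian law,
conditionally on $(\s(0),m,H)$.

\emph{Step 2: the law of $\s(0)$.} Use Lemma \ref{fdt} on $(0,\ep]$, with
$\Phi$ a bounded Lipschitz function $W$ of long future averages of $\s$
and $h$. The sum over rings is bounded in $L^2$. So we may replace these
averages by past ones, with an error that vanishes as their length
grows. The sum can then be replaced by its compensator. Passing to the
limit, dividing by $\ep$ and letting $\ep\dto0$, we find
$$
\EE\bigl[(\s(0)-\tanh h(0))\,\varphi(h(0))\,W(m,H)\bigr]=0 .
$$
Thus $\s(0)$ has law $p(\cdot|h(0))$ given $(h(0),m,H)$. By Step 1,
given $(\s(0),m,H)$ the field $h(0)$ is Gaussian with mean
$H+\chi_G\s(0)$ and variance $\chi_G$. By Bayes' formula these two
statements force $\s(0)$ to have law $p(\cdot|H)$ given $(m,H)$.
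Finally, \eqref{slow} gives $\EE[\s(0)|m,H]=m$. Hence $m=\tanh H$.
\end{proof}

\section{The spectral measure near the origin}\label{spectral}

Put $\hat c_G(\la):=\int(\la+x)^{-1}\mu_G(dx)$. Since
$c_G=\nu(q+c)-\nu(q)$ and $\nu$ is convex on $[0,1]$, we have
$\hat c_G\geq\nu'(q)\hat c$.

The process of Proposition \ref{equil} is a component of a reversible
Markov process. Suppose first that $\mu_G=\sum_kv_k\delta_{x_k}$ is a
finite sum. Let
$$
d\eta_k=-x_k(\eta_k-v_k\s)\,dt+\sqrt{2x_kv_k}\,dB_k,
$$
with independent Brownian motions $B_k$, and update $\s$ at rate one in
the field $h=H+\sum_k\eta_k$. The process $(\s,\eta)$ is reversible for
the measure under which $\s$ has law $p(\cdot|H)$ and, given $\s$, the
$\eta_k$ are independent Gaussians with mean $v_k\s$ and variance $v_k$.
We denote this measure by $E$. Solving the equation for $\eta_k$ shows
that $\s$ is exactly the process of Proposition \ref{equil}. The
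Dirichlet form is
$$
\cE(f)=\sum_kx_kv_k\,E(\partial_{\eta_k}f)^2
+E\bigl[\sech^2(h)\,(\partial_\s f)^2\bigr].
$$
For an observable $g$, the resolvent satisfies
\begin{equation}\label{var}
\begin{split}
|g|_\la^2:=\int_0^\infty e^{-\la t}E\,g(0)g(t)\,dt
&=\sup_f\bigl\{2Egf-\la Ef^2-\cE(f)\bigr\}\\
&=\sup_f\frac{(Egf)^2}{\la Ef^2+\cE(f)} .
\end{split}
\end{equation}

We shall bound $|\s-m|_\la$ and $|\s|_\la$ in terms of $H$ and $\mu_G$
only. By the proof of Lemma \ref{lip}, the law of $\s$ on bounded
intervals depends continuously on $c_G$. Such bounds therefore extend to
general $\mu_G$ by weak approximation. We then average over $H$, using
$\EE|\s-m|^2_\la=\hat c(\la)$.

\begin{prop}\label{lower}
For all $\la>0$,
\begin{equation}\label{key}
\bigl(1-\nu'(q)A\bigr)\hat c(\la)
+\la\hat c(\la)\bigl(1+\nu'(q)\hat c(\la)\bigr)\geq A .
\end{equation}
In particular $\nu'(q)A\leq1$, and equality implies \eqref{sing}.
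\end{prop}

\begin{proof}
Let $a:=1-m^2$ and $u:=1+\hat c_G(\la)$. In \eqref{var} take $g=\s-m$ and
$$
f=\s-m+\sum_k\frac{\eta_k-v_km}{\la+x_k}
=u(\s-m)+\sum_k\frac{\eta_k-v_k\s}{\la+x_k}.
$$
Then $Egf=ua$ and $\la Ef^2+\cE(f)\leq\la u^2a+\hat c_G(\la)+1\leq
u(1+\la u)$. Averaging over $H$ gives $\hat c(\la)\geq Au/(1+\la u)$.
The right side increases with $u$, and $u\geq1+\nu'(q)\hat c(\la)$. This
proves \eqref{key}.

Divide \eqref{key} by $\hat c(\la)$ and let $\la\dto0$. As
$\la\hat c(\la)\to0$, we get $\nu'(q)A\leq1$. If equality holds, then
$y=\nu'(q)\hat c(\la)$ satisfies $y(1+y)\geq1/\la$, whence
$y+\frac12\geq\la^{-1/2}$.
\end{proof}

A nonlinear test function produces the dynamical temperature.

\begin{prop}\label{plateau}
We have $F(\nu(r)-\nu(q))\leq r$ for all $r\in(q,1)$. Consequently, for
$\beta>\beta_d$ there is $q_*>0$ such that $q\geq q_*$ in every limit
state.
\end{prop}

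\begin{proof}
Let $\eta:=\sum_k\la\eta_k/(\la+x_k)$ and $v:=\la\hat c_G(\la)$. Given
$\s$, the variable $\eta$ is Gaussian with mean $v\s$ and variance
$v':=\sum_kv_k\la^2/(\la+x_k)^2$. Put
$\varphi(y):=\EE\tanh(H+y+\sqrt{v-v'}Z)$, the mean being over $Z$ only.
Then $\cE(\varphi(\eta))=\la(v-v')E\varphi'(\eta)^2$. Bessel's
inequality for the pair $1,Z$ gives
$$
\varphi(y)^2+(v-v')\varphi'(y)^2\leq\EE\tanh^2(H+y+\sqrt{v-v'}Z).
$$
Let $y_v:=v\s+\sqrt vZ$, and note that $\tanh(H+y_v)=E[\s|y_v]$. Taking
$f=\varphi(\eta)/\la$ in \eqref{var}, we obtain
$$
\la|\s|_\la^2\geq2E\,\s\tanh(H+y_v)-E\tanh^2(H+y_v)=E\,(E[\s|y_v])^2 .
$$
After averaging over $H$, the spin $\s$ is uniform. Dropping $H$ from
the conditioning can only decrease the last expression, and it then
equals $F(v)$. This interpretation also shows that $F$ is increasing.

So $r(\la):=\la\int_0^\infty e^{-\la t}k_\s(t)dt\geq F(v)$. By Jensen's
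inequality $v\geq\nu(r(\la))-\nu(q)$. The continuous function $r(\la)$
takes every value in $(q,1)$, which proves the first claim.

If $\beta>\beta_d$, choose $r\in(0,1)$ with $F(\nu(r))>r$. For this $r$
the first claim excludes all sufficiently small $q$.
\end{proof}

\begin{prop}\label{upper}
If $q=0$ and $\nu'(0)<1$, then $\int x^{-1}\mu(dx)<\infty$.
\end{prop}

\begin{proof}
Here $H=0$. Fix $x_0>0$, and call the mode $k$ slow if $x_k<x_0$ and
fast otherwise. Let $\eta$ be the sum of the slow $\eta_k$, and let $v$
be the sum of their weights $v_k$. We decompose
$$
\s=(\s-\tanh\eta)+\bigl(\tanh\eta-E[\tanh\eta|\s]\bigr)+F(v)\s ,
$$
and we note that $F(v)\leq v$.

For the second term, keep only the slow modes in $\cE$. This increases
\eqref{var}, and it leaves a stationary Gaussian process $\eta$ with
$\s$ frozen. As $\tanh$ is $1$-Lipschitz, the Hermite expansion bounds
the covariance of $\tanh\eta$ by that of $\eta$. So the second term has
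norm at most $\hat c_G(\la)^{1/2}$.

For the first term, let $T:=E[\tanh h\,|\,\s,\text{slow modes}]$. Given
the slow modes, $\s$ has mean $\tanh\eta$ and $\s-T$ has mean zero.
Hence $\s-T=\theta\,(\s-\tanh\eta)$, where $\theta:=1-\partial_\s T$
depends only on $\eta$ and $\theta\geq1-\tanh\chi_G$. Thus
$$
\s-\tanh\eta=\frac{\s-\tanh h}\theta+\frac{\tanh h-T}\theta .
$$
Test this against $f$. The first fraction contributes
$E[\theta^{-1}\sech^2(h)\,\partial_\s f]$. The second is controlled by
the Poincar\'e inequality for the fast modes, whose gap is at least
$x_0$. So $|\s-\tanh\eta|_\la\leq K$, with $K$ depending only on $x_0$
and $\chi_G$. Altogether,
$$(1-v)\,\hat c(\la)^{1/2}\leq\hat c_G(\la)^{1/2}+K .$$

Since $c(t)\to0$, for every $\ep>0$ we have
$\hat c_G\leq(\nu'(0)+\ep)\hat c+K_\ep$. Also $v\to0$ as $x_0\dto0$.
Choosing $\ep$ and $x_0$ small shows that $\hat c$ is bounded.
\end{proof}

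\section{Visiting only marginal states}\label{marginal}

We now show that the stability inequality is saturated whenever $q>0$.
The idea is to run two copies of the dynamics that share their noise up
to some time. By varying that time we make the two magnetisations close
but distinct. Only a marginal state can accommodate such a pair.

\subsection{Two copies of the effective spin}

We return to the original time variable and fix a horizon $w$. The
\emph{noise} of the effective spin consists of its initial value, its
clock, and the uniform variables used for the updates. For $s\in[0,w]$,
let two copies share their noise up to time $s$ and use independent
noise afterwards. For $s\in[-1,0)$, let them share only the initial
value, and this only with probability $1+s$.

Let $\cK_s$ be the set of kernels $Q$ on $[0,w]^2$ such that $Q$ and
$C-Q$ are positive semidefinite and $Q(u,u)=1$ for $0\leq u<s$. For
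$Q\in\cK_s$, drive copy $a\in\{1,2\}$ by $G^a=G^c+G^{a,\perp}$. The three
Gaussian processes on the right are independent, with covariances
$\nu(Q)$ for $G^c$ and $\nu(C)-\nu(Q)$ for $G^{a,\perp}$. Both kernels
are positive semidefinite by Schur's theorem.

Each copy has the law of the effective spin. Let $\cG$ be generated by
$G^c$ and the shared noise. Given $\cG$, the two copies are independent
and identically distributed.

\begin{lemma}\label{pair}
There is a unique $Q_s\in\cK_s$ for which
$Q_s(t,t')=\EE\,\s^1(t)\s^2(t')$. It depends continuously on $s$, and
$Q_{-1}=0$, $Q_w=C$.
\end{lemma}

\begin{proof}
By conditional independence, the map $Q\mapsto\EE\,\s^1(t)\s^2(t')$
preserves $\cK_s$. The proof of Lemma \ref{lip} applies to the pair,
shared rings being counted once. So, for two kernels at distance
$\delta(u)$ in the supremum norm on $[0,u]^2$, the images are at
distance at most $K\int_0^t\delta(u)du$ on $[0,t]^2$. The map is
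therefore a contraction for an exponentially weighted norm.

If $s<s'$, then $\cK_{s'}\subset\cK_s$, and the two noise couplings can
be made to agree outside an event of probability $K(s'-s)$. This gives
continuity. The endpoint values follow from uniqueness, since $\nu(0)=0$
and $\EE\s(t)=0$.
\end{proof}

From now on we use $Q=Q_s$. Then $G^a(t)\mapsto\Psi(\s^a(t))$ is an
isometry jointly in $a=1,2$.

\subsection{Marginal stability}

\begin{prop}\label{marg}
If $q>0$, then $\nu'(q)A=1$.
\end{prop}

\begin{proof}
Let $w=w_n$. We write $o(1)$ for terms that vanish in $L^2$ as
$n\uto\infty$ and then $L\uto\infty$.

\emph{Step 1: one copy.} Set
$$
m_L:=\EE[\s(w)|\cF_{w-L}],\qquad G_L:=\EE[G(w)|\cF_{w-L}],\qquad
\zeta_L:=\int_0^{w-L}R(w,u)G(u)\,du ,
$$
and $Y_L:=Y_{w,L}$. By \eqref{slow}, \eqref{Ylim} and Proposition
\ref{equil},
\begin{equation}\label{T1}
m_L=\tanh(G_L+Y_L)+o(1).
\end{equation}

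Let $\Pi$ be the orthogonal projection on the closed span of $G$. By
\eqref{ibp}, $\Pi\s(w)=\int_0^wR(w,u)G(u)du$. Conditioning on
$\cF_{w-L}$ commutes with $\Pi$. Using \eqref{slow} and
$\int_0^\infty(-c')=\chi$, we get
\begin{equation}\label{T2}
\Pi m_L=\zeta_L+\chi G_L+o(1).
\end{equation}
In particular, $\|\zeta_L\|$ stays bounded.

By \eqref{proj}, $G_L$ corresponds to a projection of $\Psi(m_L)$. Both
vectors have squared norm $\nu(q)+o(1)$. Hence
\begin{equation}\label{T3}
G_L\ \mapsto\ \Psi(m_L)+o(1).
\end{equation}

\emph{Step 2: two nearby copies.} Fix a small $\ep\in(0,2q)$. By Lemma
\ref{pair}, the quantity $\|m^1_{w,L}-m^2_{w,L}\|^2$, with $m_{w,L}$ as
in \eqref{mY}, moves continuously from $2q+o(1)$ to $0$ as $s$ runs over
$[-1,w]$. Choose $s$ so that it equals $\ep$. Put
$$
\delta:=m^1_L-m^2_L,\qquad \gamma:=G^1_L-G^2_L,\qquad
z:=\zeta^1_L-\zeta^2_L,\qquad y:=Y^1_L-Y^2_L ,
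$$
and $m^c:=\EE[m^1_L|\cG]$. The pair $(\gamma,z)$ is Gaussian and
independent of $m^c$. Since $m_L=m_{w,L}+o(1)$, and by \eqref{T2} and
\eqref{T3}, the following hold up to $o(1)$:
\begin{equation}\label{ids}
\begin{gathered}
\|\delta\|^2=2\|m^a_L-m^c\|^2=\ep,\qquad
\EE\,\delta z=\|z\|^2+\chi\,\EE\,\gamma z,\\
\|\gamma\|^2=2\nu(q)-2\nu(q-\ep/2)=\nu'(q)\ep+O(\ep^2).
\end{gathered}
\end{equation}

\emph{Step 3: the memory term.} We claim that
\begin{equation}\label{yz}
\|y\|^2\leq\bigl(\nu'(q)+K\ep+o(1)\bigr)\|z\|^2 .
\end{equation}
Let $W^a:=\int_0^{w-L}R(w,u)\Psi(\s^a(u))du$ be the image of
$\zeta^a_L$. For $u\leq w-L$ we have $C(w,u)=\EE\,m_L^a\s^a(u)$. Hence,
for every random variable $e$,
$$\EE\,Y_L^ae=\langle W^a,\Psi'(m_L^a)e\rangle .$$
If $y\neq0$, let $e^a$ be the unit vector in the direction of
$Y^a_L-\EE[Y^a_L|\cG]$. Then $\EE\,Y_L^ae^a=\|y\|/\sqrt2$. Moreover
$e^a$ is orthogonal to all functions of $\cG$ and of the other copy.
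Differentiating $\langle\Psi(f),\Psi(g)\rangle=\nu(\EE fg)$, we see that
the vectors $V^a:=\Psi'(m^a_L)e^a$ are orthogonal, that
$\langle W^1,V^2\rangle=\langle W^2,V^1\rangle=0$, and that
$$
\|V^a\|^2=\nu'(\|m_L\|^2)+\nu''(\|m_L\|^2)\,(\EE\,m^a_Le^a)^2
\leq\nu'(q)+K\ep+o(1).
$$
Thus
$$
\sqrt2\,\|y\|=\langle W^1-W^2,V^1-V^2\rangle\leq\sqrt2\,\|z\|\,\|V^1\|,
$$
which is \eqref{yz}.

\emph{Step 4: conclusion.} Pass to a joint limit in law, keeping the
notation. Then \eqref{ids} and \eqref{yz} hold without the $o(1)$ terms,
the second by Fatou's lemma. By \eqref{T1} and the mean value theorem,
$$\delta=a\,(\gamma+y),$$
where $a=1-\tilde m^2$ for some $\tilde m$ between the two
magnetisations. So $\|a-(1-(m^c)^2)\|\leq K\sqrt\ep$. As $(\gamma,z)$ is
Gaussian and independent of $m^c$, any two variables $g,g'$ from
$\{\gamma,z\}$ satisfy
$$
\bigl|\EE\,agg'-\chi\EE gg'\bigr|+\bigl|\EE\,a^2gg'-A\,\EE gg'\bigr|
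\leq K\sqrt\ep\,\|g\|\,\|g'\| .
$$
Insert $\delta=a(\gamma+y)$ into the identity for $\EE\,\delta z$. The
terms $\chi\EE\gamma z$ cancel, and we are left with
$$
\|z\|^2\leq\|y\|\,\|az\|+K\sqrt\ep\,\|\gamma\|\,\|z\|
\leq\bigl(\nu'(q)A+K\sqrt\ep\bigr)^{1/2}\|z\|^2+K\ep\|z\| .
$$

Suppose that $\nu'(q)A<1$. For small $\ep$ this gives $\|z\|\leq K\ep$,
and hence $\|y\|\leq K\ep$. But then
$$
\sqrt\ep=\|\delta\|\leq\|a\gamma\|+K\ep
\leq\bigl(\nu'(q)A+K\sqrt\ep\bigr)^{1/2}\sqrt\ep+K\ep ,
$$
which is false for small $\ep$. The opposite inequality is in
Proposition \ref{lower}.
\end{proof}

\subsection{Long-term memory}

\begin{prop}\label{memory}
For every $q_*>0$ there is $\kappa>0$ such that $\EE|Y|\geq\kappa$ in
every limit state with $q\geq q_*$.
\end{prop}

\begin{proof}
Recall that $\bar G$ has the law of $\sqrt{\nu(q)}Z$. Consider the
continuous function
$$
d(q):=\bigl|\EE\tanh^2\bar G-q\bigr|+\bigl|\nu'(q)\,\EE\sech^4\bar G-1\bigr| .
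$$
The Gaussian Poincar\'e inequality is strict for $\tanh$, and
$\nu(q)\leq q\nu'(q)$. For $q>0$ this gives
$$\EE\tanh^2\bar G<\nu(q)\,\EE\sech^4\bar G\leq q\,\nu'(q)\,\EE\sech^4\bar G.$$
So $d$ has no zero on $[q_*,1]$, and it is bounded below there. On the
other hand, $m=\tanh(\bar G+Y)$ satisfies $\EE m^2=q$ and
$\nu'(q)\EE(1-m^2)^2=1$. Hence $d(q)\leq K\,\EE|Y|$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main1}.} The inequality is in
Proposition \ref{lower}. If $q=0$, then $H=\bar G=0$ and so $Y=0$.
Together with Proposition \ref{memory}, this shows that (i) and (ii) are
equivalent. Proposition \ref{marg} gives (ii)$\Rightarrow$(iii), and
Proposition \ref{lower} gives (iii)$\Rightarrow$(iv). The implication
(iv)$\Rightarrow$(v) is clear. Finally, if $q=0$ then $A=1$, so
$\nu'(0)\leq1$ and therefore $\nu'(0)<1$. Proposition \ref{upper} then
shows that (v) fails.\qed

\medskip
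\noindent\emph{Proof of Theorem \ref{main2}.} By Proposition
\ref{plateau}, every limit state has $q\geq q_*$. The assertions on
limit states follow from Propositions \ref{marg}, \ref{lower} and
\ref{memory}. Every sequence of waiting times has a subsequence defining
a limit state, so $\liminf_wC(w+\tau,w)\geq q_*$.

Since $R\geq0$, for $L\geq\tau$ we have
$$|Y_{w,L}|\leq\nu'(1)\,\cM(w,w-L)\leq\nu'(1)\,\cM(w,w-\tau).$$
By Fatou's lemma, $\nu'(1)\liminf_n\cM(w_n,w_n-\tau)\geq\EE|Y|$ along
any sequence defining a limit state. Proposition \ref{memory} completes
the proof.\qed

\appendix

\section{The thermodynamic limit}\label{limit}

We prove Proposition \ref{dmft} on an interval $[0,T]$. Constants may
depend on $T$.

By \emph{data} we mean a positive semidefinite kernel $C$ with
$|C|\leq1$, and a function $\Lambda(t,s)$, $s\leq t$, with
$\Lambda(t,0)=0$. They define a spin in the field
$$h(t)=G(t)+\int_0^t\s(u)\Lambda(t,du),$$
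where $G$ has covariance $\nu(C)$. The integral is a finite sum, because
$\s$ is piecewise constant. If $u_1<\dots<u_k$ are the rings and $s_l$
the outcomes of the updates, then
\begin{equation}\label{expl}
\EE_{C,\Lambda}\Phi=\EE\sum_{s_1,\dots,s_k=\pm1}\Phi\,
\prod_{l=1}^kp(s_l|h(u_l)),
\end{equation}
where the mean on the right is over $\s(0)$, the clock and $G$.

Call $\Phi$ \emph{admissible} if it is a function of $\s(0)$, the rings,
the outcomes, and the values of $h$ at the rings and at finitely many
further times, and if it is bounded by $K^{k+1}$ together with its first
two derivatives in these values. Shifting $G$ to $G+\ep f$ in
\eqref{expl} gives
\begin{equation}\label{shift}
\partial_\ep\EE\Phi\big|_{\ep=0}=\EE\Bigl[D_f\Phi+\Phi\int_0^Tf\,dM\Bigr],
\end{equation}
where $D_f$ differentiates the values of $h$ in the direction $f$. For
$g$ in the closed span of $G$, Gaussian integration by parts then yields
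\begin{equation}\label{ibp}
\EE\,g\Phi=\EE\Bigl[D_f\Phi+\Phi\int_0^Tf\,dM\Bigr],\qquad
f(u):=\Cov(g,G(u)).
\end{equation}

\begin{lemma}\label{lip}
Let $\Phi$ be admissible and depend only on the path up to time $t$. For
two sets of data,
$$
\bigl|\EE_{C,\Lambda}\Phi-\EE_{\tilde C,\tilde\Lambda}\Phi\bigr|\leq
\EE\Bigl[K^{k+1}\sum_{u'\leq u}
\bigl(|C-\tilde C|+|\Lambda-\tilde\Lambda|\bigr)(u,u')\Bigr],
$$
where $u,u'$ run over the rings in $[0,t]$ and the further times.
\end{lemma}

\begin{proof}
Given the clock, the sum in \eqref{expl} is a smooth function of finitely
many Gaussian variables and of the listed values of $\Lambda$. Its first
two derivatives are bounded by $K^{k+1}$. Interpolate the covariance and
$\Lambda$ linearly, and use Gaussian integration by parts.
\end{proof}

\subsection{The fixed point}
Define a map on data by
$$
C'(t,s):=\EE_{C,\Lambda}\,\s(t)\s(s),\qquad
\Lambda'(t,s):=\EE_{C,\Lambda}\,\s(t)\int_0^s\nu'(C'(t,u))\,dM(u).
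$$
Suppose that two sets of data are at distance $\Delta(t)$ in the supremum
norm up to time $t$. The rings are Poisson, so by Lemma \ref{lip} their
images are at distance at most $K\int_0^t\Delta(u)du$. Hence the map has
a unique bounded fixed point, which is reached by iteration. For it,
$s\mapsto\EE\,\s(t)M(s)$ is $1$-Lipschitz. Calling its derivative
$R(t,s)$, we obtain \eqref{field} and \eqref{self}.

The map preserves the conditions that $C\geq0$ and that
$\Lambda(t,\cdot)$ is nondecreasing. Indeed, under these conditions and
given the clock, $\s(t)$ is an increasing function of $G$, of $\s(0)$ and
of suitably oriented uniform variables. It has mean zero by symmetry.
Gaussian vectors with nonnegative covariances are positively associated
\cite{P}, so $C'\geq0$. By \eqref{shift}, $\EE\,\s(t)\int f\,dM\geq0$
for $f\geq0$, so $\Lambda'(t,\cdot)$ is nondecreasing. Starting the
iteration from $C=1$, $\Lambda=0$, we conclude that $C\geq0$ and
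$R\geq0$.

\subsection{Removing one spin}
Define the empirical data $C_N$ and
$$
\Lambda_N(t,s):=\frac1N\sum_j\s_j(t)\int_0^s\nu'(C_N(t,u))\,dM_j(u).
$$
Write $h_j=\hat h_j+\s_1\partial_jh_1$ for $j\geq2$. Let $\cX$ consist
of the couplings not containing site $1$, and of the clocks and paths of
the other sites. Let $\hat M_j$, $\hat C$ and $\hat\Lambda$ be defined as
before, but with $\hat h_j$ in place of $h_j$ and with sums over
$j\geq2$. They are functions of $\cX$.

Let $\hat P$ be the following reference measure. The sites $j\geq2$
evolve in the fields $\hat h_j$. The Gaussian field $h_1(\cdot)$, the
initial value $\s_1(0)$ and the clock of site $1$ are independent of
them. The outcomes $s_1,\dots,s_k$ at site $1$ have counting measure.

For a ring $e=(j,u)$ with $j\geq2$, let $x_e:=\s_1(u)\,\partial_jh_1(\s(u-))$,
and let $\hat M_e$ and $\hat h_e$ be the jump of $\hat M_j$ and the value
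of $\hat h_j$ there. By Taylor's formula, the true law has density
$$
\varrho=\prod_lp(s_l|h_1(u_l))\,\exp\Bigl(S-\frac12\sum_ex_e^2\sech^2\hat h_e
+O\Bigl(\sum_e|x_e|^3\Bigr)\Bigr),\qquad S:=\sum_ex_e\hat M_e ,
$$
with respect to $\hat P$. For configurations $\s,\s'$ with overlap $r$,
the definition of $\cH_N$ gives
\begin{align*}
\Cov(h_1(\s),h_1(\s'))&=\nu(r)+O(N^{-1}),\\
\Cov(h_1(\s),\partial_jh_1(\s'))&=N^{-1}\nu'(r)\s_j+O(N^{-2}),\\
\Cov(\partial_ih_1(\s),\partial_jh_1(\s'))
&=N^{-1}\nu'(r)\delta_{ij}+O(N^{-2}).
\end{align*}

Under $\hat P$, given everything except $h_1(\cdot)$, the variable $S$
is Gaussian. Call its variance $V$. We claim that
$$V-\sum_ex_e^2\sech^2\hat h_e\to0\qquad\text{in $\hat P$-measure.}$$
By the last covariance formula, the sum equals
$N^{-1}\nu'(1)\sum_e\sech^2\hat h_e+o(1)$. So does the diagonal part of
$V$, since $\hat M_e^2-\sech^2\hat h_e$ are bounded martingale
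differences. The off-diagonal part of $V$ is a martingale
$\sum_eb_e\hat M_e$ with predictable coefficients
$|b_e|\leq K(n_j/N+n/N^2)$. Here $n_j$ is the number of rings of the
site of $e$, and $n=\sum_jn_j$. Its variance is $O(1/N)$, and the claim
follows. The cubic term also tends to zero.

Therefore $\varrho-\varrho'\to0$ in $\hat P$-measure, where
$$\varrho':=\prod_lp(s_l|h_1(u_l))\,e^{S-V/2}.$$
The densities $\varrho'$ are uniformly integrable, since $V$ is tight.
The factor $e^{S-V/2}$ shifts the Gaussian variable $h_1(t)$ by
$$
\frac1N\sum_{e=(j,u)}\s_1(u)\,\s_j(t)\,\nu'(\hat C(t,u-))\,\hat M_e+o(1)
=\int_0^t\s_1(u)\,\hat\Lambda(t,du)+o(1).
$$
The rings after time $t$ have disappeared because they form a martingale
of variance $O(1/N)$.

Comparing with \eqref{expl}, we see that $\varrho'$ has total mass
tending to $1$. As $\varrho$ has mass $1$, Scheff\'e's argument gives
$\varrho-\varrho'\to0$ in $L^1(\hat P)$. Consequently, for admissible
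$\Phi$ evaluated at site $1$,
\begin{equation}\label{cav}
\EE\bigl|\,\EE[\Phi_1|\cX]-\EE_{\hat C,\hat\Lambda}\Phi\,\bigr|\to0 .
\end{equation}
Here $\Phi$ may also depend on $\cX$ as a parameter. Moreover, anything
that tends to zero in $\hat P$-measure does so in true probability. In
particular, the hats may be dropped from empirical averages.

\subsection{Convergence}
Let $\Xi:=N^{-1}\sum_j\Phi_j-\EE_{C_N,\Lambda_N}\Phi$, and let $\psi$ be
the identity truncated at $\pm1$. By exchangeability,
$$\EE\,\Xi\,\psi(\Xi)=\EE\bigl[(\Phi_1-\EE_{C_N,\Lambda_N}\Phi)\,\psi(\Xi)\bigr].$$
Up to $o(1)$, $\Xi$ is a function of $\cX$. By \eqref{cav} the right
side tends to zero, and so $\Xi\to0$ in $L^1$.

Apply this to $\Phi=\s(t)\s(s)$ and to
$\Phi=\s(t)\int_0^s\nu'(C_N(t,u))dM(u)$. We find that
$(C_N,\Lambda_N)$ differs from its image under the fixed point map by
$o(1)$ in $L^1$, at each $(t,s)$. Let $(C,\Lambda)$ be the fixed point,
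and put
$$
\Delta(t):=\sup_{s\leq s'\leq t}\ \limsup_{N\uto\infty}\
\EE\bigl(|C_N-C|+|\Lambda_N-\Lambda|\bigr)(s',s).
$$
This function is bounded. Lemma \ref{lip} and Fatou's lemma give
$\Delta(t)\leq K\int_0^t\Delta$, so $\Delta=0$. The remaining assertions
of Proposition \ref{dmft} follow from \eqref{cav} and Lemma \ref{lip}.
\qed

\section{A gradient estimate}

The following bound is of Bakry--\'Emery type \cite{BE}. It holds at
every temperature.

\begin{lemma}\label{grad}
Assume \eqref{good}. There is $K$, independent of $N$, such that for all
$f:\{-1,1\}^N\to\RR^N$,
$$\sup_\s\|\nabla P_tf\|_{\rm op}\leq e^{Kt}\sup_\s\|\nabla f\|_{\rm op}.$$
\end{lemma}

\begin{proof}
Testing against unit vectors, we may assume that $f$ is scalar. Let
$g=P_tf$, $\theta_j=\tanh h_j$ and $a_{ij}=\partial_i\theta_j$. The
product rule
$\partial_i(fg)=f\partial_ig+g\partial_if-2\s_i\partial_if\partial_ig$
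gives
\begin{align*}
(\partial_t-\LL)|\nabla g|^2={}&-2|\nabla g|^2
+2\sum_{i,j}a_{ij}\,\partial_ig\,\partial_jg\\
&-\sum_{i,j}\Bigl(4\s_ia_{ij}\,\partial_ig\,\partial_i\partial_jg
+2(1-\s_j\theta_j)(\partial_i\partial_jg)^2\Bigr).
\end{align*}
Put $b_{ij}=\partial_ih_j$. By \eqref{good}, the symmetric matrix $b$
has bounded operator norm, and in particular $\sum_jb_{ij}^2\leq K$.
Since $a_{ij}=\sech^2(h_j)\,b_{ij}+O(b_{ij}^2)$, we get
$\|a\|_{\rm op}\leq K$. Also
$$a_{ij}^2\leq Kb_{ij}^2\sech^2h_j\leq2Kb_{ij}^2(1-\s_j\theta_j).$$
Completing the square, the second line is at most
$$
2\sum_{i,j}\frac{a_{ij}^2\,(\partial_ig)^2}{1-\s_j\theta_j}\leq K|\nabla g|^2 .
$$
Thus $(\partial_t-\LL)|\nabla g|^2\leq K|\nabla g|^2$, and the maximum
principle concludes the proof.
\end{proof}

\end{document}
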